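\documentclass[10pt,twoside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theo*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{exemple}[theo]{Example}
\newtheorem*{remarque*}{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\BB}{\mathbf{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Grid}{Grid}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{On the logical gates of product codes}
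\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first asymptotically good quantum LDPC codes are tensor products of two
classical codes, twisted by a group. We prove a Bravyi--K\"onig theorem for
such products, with any number of factors. Consider the CSS code in degree $j$
of a $t$--fold lifted or balanced product, and a unitary which preserves it and
spreads operators by less than about a sixth of the systole of the underlying
complex. Its logical action lies in level $\lfloor t/\min(j,t-j)\rfloor$ of the
Clifford hierarchy. This level is optimal, and all these gates together
generate a finite group, up to phases. In middle degree, a few short loops can
be allowed. It follows that, on the good codes of Panteleev--Kalachev,
Leverrier--Z\'emor and Dinur--Hsieh--Lin--Vidick, every code-preserving circuit
of constant depth which is local on the Tanner graph acts as a Clifford gate.
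Since these codes have linear distance and live on expanders, the usual
cleaning argument does not apply to them. We run it on finite coverings
instead, and we bring the conclusion back to the original code by a
cut-and-paste argument and a congruence modulo a prime.
\end{abstract}

\maketitle

\section*{Introduction}

A CSS code is a piece of a chain complex, and much of the progress on quantum
LDPC codes has come from multiplying complexes. Tillich and Z\'emor \cite{TZ}
multiplied two classical codes, Bravyi and Hastings \cite{BH} two quantum ones,
and Audoux and Couvreur \cite{AC} made a general study of the tensor product and
of its powers. The square root barrier for the minimum distance, which was the
main question at that time, was eventually left far behind by twisting the
product with a group action \cite{HHO,BE,PK}. Twisted products of two factors
provide asymptotically good LDPC codes \cite{PK,LZ1,DHLV}.

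The next question is which computations such codes support. The safest logical
gates are the unitaries which spread errors only over a bounded distance, such
as local circuits of constant depth, and the most sought after are the non
Clifford ones. They have been constructed on almost good codes \cite{LLL}, and
then on good codes \cite{LLHL}, from complexes of dimension at least three. For
codes on a Euclidean lattice, this extra dimension is known to be necessary:
Bravyi and K\"onig \cite{BK} proved that, in dimension $t$, local gates lie in
level $t$ of the Clifford hierarchy. Their result was refined by Pastawski and
Yoshida \cite{PY}.

The proof consists in deforming logical Pauli operators until their thickened
supports have no common point. It has been extended to codes with large
disjointness \cite{JKY}, with small separators \cite{BaK}, of finite metric
dimension \cite{LFL}, or with a suitable cleaning sequence \cite{Lim}. For
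untwisted products, bounds were obtained by Burton and Browne \cite{BB} for
transversal gates, and by Fu, Zheng, Li and Liu \cite{FZLL}, whose work is the
closest to ours, for several classes of constant depth circuits. A bound for
diagonal gates on codes from manifolds is given in \cite{SLK}. Some geometric
hypothesis is needed, since there are stabilizer codes with a universal set of
gates of bounded error propagation \cite{Uni}.

This method breaks down on good codes. In an expander, a bounded thickening of
a set of linear size covers almost everything, so the thickened supports of any
few logical operators always meet. The obstacle can already be seen in
\cite{AC}. Disjointness is essentially the ratio $N/K$ of the overlap criterion
of that paper, and a double counting made there bounds it by the length divided
by the distance, which is a constant for a good code. To our knowledge, no bound
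was known on the level of the constant depth local gates of any good LDPC
family.

In the present paper, we obtain the optimal bound. By a \emph{product code} we
mean the degree $j$ part of a tensor product of $t$ classical codes, pulled back
to a finite covering $M$ of the product of their graphs (Definition
\ref{def:code}). This includes lifted and balanced products, over any finite
group. The factors are only subject to a mild local condition which, for
parity-check matrices, says that all rows and columns have weight at least two.
A unitary has \emph{range} $r$ if it enlarges supports by a distance at most $r$
in $M$. Nothing else is assumed on its form, and ancillas are allowed.

\begin{theo*}[Theorem \ref{thm:main} and Corollary \ref{cor:structure}]
Let $\Q$ be a product code with $t$ factors, in degree $j\leq t/2$, and assume
that $M$ has no non contractible loop of length at most $6r+6$. Let $U$ be a
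unitary of range $r$ which preserves $\Q$.
\begin{itemize}
\item If $j=t/2$, then $U$ acts on $\Q$ as a Clifford gate.
\item If $j<t/2$, then $U$ acts as $|x\rangle\mapsto f(x)|Ax+b\rangle$, where
$A$ is an invertible linear map and $f$ is a phase polynomial of degree at most
$\lfloor t/j\rfloor$.
\end{itemize}
In both cases, these gates generate a group which is finite up to phases and
contained in level $\lfloor t/j\rfloor$ of the Clifford hierarchy.
\end{theo*}

The case $j>t/2$ is symmetric, and toric codes reach this level for every $t$
and $j$. The complexes behind the known good codes may have some short loops. In
middle degree, we can tolerate them as long as they involve fewer qubits than
the minimum distance (Theorem \ref{thm:middle}). This leads to the following.

\begin{cor*}[Corollaries \ref{cor:PK} and \ref{cor:Tanner}]
Fix $r$. Consider the good codes of Panteleev and Kalachev, those of Dinur,
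Hsieh, Lin and Vidick, or the quantum Tanner codes of Leverrier and Z\'emor,
built on Lubotzky--Phillips--Sarnak graphs. If the length is large enough, every
unitary of range $r$ which preserves the code acts on it as a Clifford gate.
\end{cor*}

As in \cite{BK}, we show that iterated commutators of $U$ with logical Pauli
operators act trivially. These commutators can be lifted to coverings of $M$. We
single out some coverings, called \emph{tame}, on which every logical Pauli
operator is a product of sparse ones, so that a support argument becomes
available. The main step is then a descent result (Theorem \ref{thm:descent}): a
circuit which acts trivially on all tame coverings acts trivially on $M$. It
combines a congruence between traces, which handles coverings of prime power
degree, with a comparison between coverings which differ by a cut and a
regluing.

Lifts of CSS codes are studied in \cite{Gue}, and lifts of locality-preserving
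unitaries in \cite{FH}. Coverings of odd degree are used in \cite{LLL} in the
opposite direction, to construct gates. Our congruence comes from the usual
count of orbits under a cyclic group, in the spirit of Murasugi's congruence for
periodic knots \cite{Mur}.

\begin{remarque*}
We only deal with unitary gates which are local in $M$. Circuits with arbitrary
connectivity and protocols with measurements are not covered. Neither are codes
on quotients by irreducible arithmetic lattices, such as those of \cite{LLHL},
since these complexes do not cover a product of graphs.
\end{remarque*}

\subsection*{Organization}
Section \ref{sec:background} recalls product codes and logical gates. In Section
\ref{sec:covers}, we lift gates to coverings and prove the descent result.
Section \ref{sec:gates} deals with tame coverings and deduces the main theorems.
They are applied to known families in Section \ref{sec:families}.

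\subsection*{Notation}
Complexes are over $\F$ and their differentials raise the degree. In a graph,
$N_r(A)$ is the set of vertices at distance at most $r$ from $A$. Coverings need
not be connected, and they are finite unless they are called universal. Pauli
operators are the multiples of the operators $X^aZ^b$, with $a$ and $b$ binary
vectors. We set $[U,P]:=UPU^{-1}P^{-1}$ and
$[U,P_1,\ldots,P_m]:=[[U,P_1,\ldots,P_{m-1}],P_m]$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Some background}\label{sec:background}

\subsection{Complexes on graphs}

\begin{defi}\label{def:graphcomplex}
Let $B$ be a finite connected bipartite graph, possibly with multiple edges,
with vertex set $V^0\sqcup V^1$. A \emph{complex on $B$} consists of a finite
dimensional $\F$--space $E_v$ with a basis for each vertex $v$, and of a linear
map $\partial_e\colon E_v\to E_w$ for each edge $e=(v,w)$ with $v\in V^0$. These
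maps add up to
\[
\partial\colon\bigoplus_{v\in V^0}E_v\longrightarrow\bigoplus_{w\in V^1}E_w .
\]
We always require that, for every vertex $v$ and every nonzero $x\in E_v$, there
are at least two edges $e$ at $v$ which do not kill $x$. This means that
$\partial_e x\neq0$ if $v\in V^0$, and that ${}^t\partial_e x\neq0$ if
$v\in V^1$.
\end{defi}

This notion is stable under transposition, which exchanges $V^0$ and $V^1$, and
under pull-back to coverings of $B$.

\begin{exemple}\label{ex:classical}
A matrix whose rows and columns have weight at least two is a complex on its
Tanner graph. A Tanner code on a graph defines a complex on the subdivided
graph, provided that the local codes are given by full rank matrices and have
distance and dual distance at least two.
\end{exemple}

\begin{lemme}\label{lem:forest}
In a covering of $B$, possibly the universal one, let $W$ be a finite set of
vertices such that the edges meeting $W$ form a forest. Then $\partial$ and
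${}^t\partial$ are injective on vectors supported in $W$.
\end{lemme}
\begin{proof}
Let $x\neq0$ be such a vector, and keep the edges at the vertices $v$ of its
support which do not kill $x_v$. They form a finite nonempty forest, none of
whose leaves is in the support of $x$. The image of $x$ is nonzero at each leaf.
\end{proof}

\subsection{Product codes}

We fix integers $0<j<t$ and complexes on graphs $B_1,\ldots,B_t$. We denote by
$\BB$ the cube complex $B_1\times\cdots\times B_t$.

\begin{defi}\label{def:code}
Let $M\to\BB$ be a covering without multiple edges. A vertex of $M$ above
$(v_1,\ldots,v_t)$ carries the space $E_{v_1}\otimes\cdots\otimes E_{v_t}$, in
degree $|\{i\mid v_i\in V^1\}|$. An edge of $M$ above an edge $e$ of $B_i$
carries the map $\partial_e$, acting on the $i$--th factor. Since squares lift,
this defines a complex $\CC(M)$.

The \emph{product code} $\Q(M)$ has one qubit for each basis vector of degree
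$j$. Its $X$--checks are the images under $\partial$ of the basis vectors of
degree $j-1$, and its $Z$--checks are the images under ${}^t\partial$ of those
of degree $j+1$. Any vertex may also carry some \emph{ancillas}, that is, extra
qubits with a single-qubit $Z$--check each.
\end{defi}

For $M=\BB$, the complex is the usual tensor product. A lifted or balanced
product for free actions of a group $G$ corresponds to
$M=(\widetilde B_1\times\widetilde B_2)/G$, with $B_i=\widetilde B_i/G$. Several
copies of a code, stacked on the same $M$, are obtained by replacing the first
factor with a direct sum of copies of itself.

We regard $\Q(M)$ as a Hilbert space and denote by $\Pi$ the projector onto it,
with the same decorations as $M$. Qubits and checks are located at vertices, and
the \emph{support} of an operator is the set of vertices on which it acts non
trivially. A check located at $x$ is supported in $N_1(x)$. A \emph{stabilizer}
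is a product of checks.

A \emph{pure operator} is an operator $X^a$ with $\partial a=0$, or $Z^b$ with
${}^t\partial b=0$, which does not act on the ancillas. Pure operators generate
the logical Pauli group, up to phases. We set
\[
\codim X^a:=j\qquad\text{and}\qquad\codim Z^b:=t-j .
\]
Transposing all the factors exchanges the two types, as well as $j$ and $t-j$.

For a covering $f\colon M'\to M$, we pull back the ancillas and get a code
$\Q(M')$. Operators $X^aZ^b$ are pulled back and pushed forward through $a$ and
$b$. The push-forward $f_*$ sends checks to checks, hence stabilizers to
stabilizers. Dually, $f^*$ preserves the property of commuting with all the
checks. Both facts remain true if $f$ misses some components of $M$.

\begin{defi}
A vertex $x$ of $M$ is \emph{$\rho$--regular} if the universal covering map is
injective on the ball of radius $\rho$ around a lift of $x$. The \emph{systole}
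$\sys(M)$ is the least length of a non contractible loop of edges.
\end{defi}

All vertices are $1$--regular, and they are all $\rho$--regular if
$\sys(M)>2\rho$. Let $x$ be $\rho$--regular. A vertex at distance $s\leq\rho$
from $x$ is $(\rho-s)$--regular. If $y\in M'$ lies above $x$, then $y$ is
$\rho$--regular and $f$ maps $N_\rho(y)$ bijectively onto $N_\rho(x)$. Every
operator $O$ supported in $N_\rho(x)$ has hence a \emph{copy} $O_y$ supported in
$N_\rho(y)$. The copies at distinct lifts of $x$ have disjoint supports.

\begin{lemme}\label{lem:local}
Let $x$ be a $(\rho+1)$--regular vertex of $M$.
\begin{enumerate}[(i)]
\item If $O$ is supported in $N_\rho(x)$ and $O\Pi=0$, then $O_y\Pi'=0$ for
every copy of $O$ in a covering $M'$.
\item If $A\subset N_\rho(x)$, then every pure operator coincides on $A$ with a
product of checks of the same type located in $N_1(A)$.
\end{enumerate}
\end{lemme}
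\begin{proof}
The universal covering is a product of $t$ trees. Its complex of finitely
supported vectors is a tensor product of $t$ maps, which are injective by Lemma
\ref{lem:forest}. By the K\"unneth formula, it is exact in degree $j<t$. Now let
$a$ be supported in $N_\rho(x)$, with $\partial a=0$. Its copy in the universal
covering is killed by $\partial$, so it is the image of a finitely supported
vector. Pushing forward, we see that $X^a$ and all its copies are stabilizers.
The same holds for $Z$. Consequently, every operator $X^aZ^b$ which is supported
in $N_\rho(x)$ and commutes with the checks is a stabilizer, and so are its
copies.

For (i), expand $O$ into Pauli operators $E$ supported in $N_\rho(x)$. The
operators $E\Pi$ with distinct syndromes have orthogonal images. Two operators
$E$ with the same syndrome differ by a phase and a stabilizer $S$ supported in
$N_\rho(x)$. Hence $O$ is a linear combination of terms $E(S-1)$, and the copies
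of these terms kill $\Pi'$.

For (ii), consider a pure operator $X^a$. A vector $b$ which is supported in $A$
and orthogonal to the $X$--checks defines a stabilizer $Z^b$, so it is
orthogonal to $a$. The restriction of $a$ to $A$ is therefore a sum of
restrictions of $X$--checks. The other type is symmetric.
\end{proof}

\subsection{Logical gates}

A \emph{logical gate} is a unitary which preserves $\Q(M)$. It \emph{acts
trivially} if its restriction to $\Q(M)$ is the identity. A unitary $U$ has
\emph{range $r$} if $\supp(UOU^{-1})\subset N_r(\supp O)$ for every operator
$O$. For instance, a circuit of depth $D$ whose gates act on qubits sharing a
check has range $2D$. Ranges add up under products. Moreover, $U^{-1}$ has the
same range as $U$, since the condition says that $UOU^{-1}$ commutes with $O'$
whenever the supports of $O$ and $O'$ are more than $r$ apart.

If $P$ is a Pauli operator and $P_0$ is its restriction to $\supp U$, then
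$[U,P]=[U,P_0]$. For $U$ of range $r$, the commutator has hence range $2r$ and
satisfies
\begin{equation}\label{eq:support}
\supp\,[U,P]\subset\supp U\cap N_r(\supp U\cap\supp P).
\end{equation}
It is equal to $1$ if the supports of $U$ and $P$ are disjoint.

The first level of the \emph{Clifford hierarchy} consists of the Pauli
operators. They are the unitaries which commute with all Pauli operators up to
phases. A unitary $U$ is in level $\ell+1$ if $UPU^{-1}$ is in level $\ell$ for
every Pauli operator $P$. The second level is the Clifford group.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Coverings of product codes}\label{sec:covers}

\subsection{Lifts of gates}

\begin{defi}
A \emph{circuit} on $M$, of depth $D$ and radius $\rho$, is a product of $D$
layers. Each layer is a product of operators with disjoint supports, called its
\emph{factors}. Each factor is given with a ball which contains its support, of
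some radius $\rho'\leq\rho$ and with a $\rho'$--regular center. The \emph{lift}
of the circuit to a covering is obtained by replacing each factor with the
product of all its copies.
\end{defi}

The lift is a circuit with the same depth and radius. We shall never need a
bound on the depth, so any product of local operators can be viewed as a
circuit, with one factor in each layer.

Let $U$ be a logical gate of range $r$ on $M$, and $f\colon M'\to M$ be a
covering. Let $O$ be an operator supported at a vertex $y$ such that $f(y)$ is
$3r$--regular. We view $O$ as an operator at $f(y)$ and set
$\alpha(O):=(UOU^{-1})_y$.

\begin{lemme}\label{lem:lift}
\begin{enumerate}[(i)]
\item The map $\alpha$ extends to a unital $*$--homomorphism on the operators
supported above $3r$--regular vertices, with
$\supp\alpha(O)\subset N_r(\supp O)$. It sends unitary Pauli operators to
unitaries of range $2r$.
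\item If $S$ is a check located above a $(3r+3)$--regular vertex, then
$\alpha(S)\Pi'=\Pi'$.
\item Let $P$ be a pure operator on $M$ supported on $(3r+3)$--regular vertices.
Then $UPU^{-1}$ is a circuit whose lift is $\alpha(f^*P)$, and this lift is a
logical gate.
\item If $\sys(M)>6r+6$, then $\alpha$ is the conjugation by a logical gate $U'$
of range $r$.
\end{enumerate}
\end{lemme}
\begin{proof}
(i) Let $O$ and $O'$ be supported at distinct vertices $y$ and $y'$. We must
check that $\alpha(O)$ and $\alpha(O')$ commute. If $y$ and $y'$ are more than
$2r$ apart, their supports are disjoint. Otherwise, $f(y)\neq f(y')$, and they
are the copies, in the same ball $N_{3r}(y)$, of two commuting operators. The
image of a Pauli operator is a product of commuting unitaries supported in balls
of radius $r$, so it has range $2r$.

(ii) The operator $\alpha(S)-1$ is a copy of $U(f_*S)U^{-1}-1$, which is
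supported in a ball of radius $r+1$ and kills $\Pi$. We apply Lemma
\ref{lem:local}(i).

(iii) Write $P=\prod_xP_x$, with $P_x$ supported at $x$. Then $V:=UPU^{-1}$ is
the product of the factors $UP_xU^{-1}$, and its lift is $V':=\alpha(f^*P)$. Let
$S$ be a check located at $y\in M'$. If $f(y)$ is at distance more than $r+1$
from $\supp P$, then $V'$ commutes with $S$. Otherwise, $f(y)$ is
$(2r+2)$--regular. As the factors commute, only those centered in $N_{r+1}(y)$
contribute to $V'SV'^{-1}$. This operator is hence the copy of $V(f_*S)V^{-1}$,
which is supported in $N_{2r+1}(f(y))$, and Lemma \ref{lem:local}(i) applies. In
both cases, $V'SV'^{-1}\Pi'=\Pi'$. So $V'^{-1}$ preserves $\Q(M')$, and so does
$V'$.

(iv) The map $\alpha$ is now an automorphism of a full matrix algebra, hence the
conjugation by a unitary $U'$. It has range $r$ by (i), and it is a logical gate
by (ii).
\end{proof}

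\subsection{A descent result}

For coverings $B_i'\to B_i$, we denote by $M(B_1',\ldots,B_t')$ the pull-back of
$M$ to $B_1'\times\cdots\times B_t'$. It is a covering of $M$, and each of its
vertices $x$ has coordinates $x_i\in B_i'$.

Let $\Omega$ be a fiber of $M\to\BB$, and $G_i$ be the image of $\pi_1(B_i)$ in
the permutation group of $\Omega$. The map $\pi_1(B_i)\to G_i$ defines a
principal $G_i$--covering of $B_i$. For every covering $B'\to B_i$, we denote its
pull-back by $\widetilde{B'}\to B'$.

\begin{defi}
A covering $B'\to B_i$ is \emph{$L$--tame} if it has girth more than $L$, and if
$\widetilde{B'}\to B'$ becomes trivial after removing from $B'$ some vertices
which are pairwise at distance more than $L$. We call these vertices the
\emph{defects}. We say that $M(B_1',\ldots,B_t')$ is $L$--tame if all the $B_i'$
are.
\end{defi}

\begin{theo}\label{thm:descent}
Let $K$ be a circuit on $M$ with unitary factors, all of whose lifts are logical
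gates. Assume that, for some $L$, the lift of $K$ acts trivially on every
$L$--tame covering. Then $K$ acts trivially.
\end{theo}

The rest of this section is devoted to the proof.

\subsection{A congruence}

\begin{lemme}\label{lem:congruence}
Let $K$ be a circuit on $M$ whose factors have their matrix entries in a subring
$\mathcal R$ of $\mathbb C$. Let $K'$ be its lift to a regular covering whose
group has order $p^k$, with $p$ prime. Then
$\tr K'\equiv(\tr K)^{p^k}$ modulo $p\mathcal R$.
\end{lemme}
\begin{proof}
The covering is a tower of cyclic coverings of degree $p$, so we may assume that
$k=1$. If $\Lambda_1,\ldots,\Lambda_D$ are the layers of $K$, then
\[
\tr K=\sum_{z}w(z),\qquad\text{with}\quad
w(z):=\prod_{a\in\mathbb Z/D}\langle z_{a+1}|\Lambda_a|z_a\rangle ,
\]
where $z$ runs over the $D$--tuples of computational basis vectors. The same
formula holds for $K'$, with weights $w'$ which are invariant under the deck
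group. Each non trivial orbit contributes an element of $p\mathcal R$. The fixed
tuples are the pull-backs $f^*z$, and $w'(f^*z)=w(z)^p$ since each factor has $p$
copies. Hence $\tr K'\equiv\sum_zw(z)^p\equiv(\tr K)^p$.
\end{proof}

\subsection{Switches}

We now work in a single direction $i$. We fix a connected covering $B$ of $B_i$,
and a covering of each of the other graphs. We denote by $Y$ the corresponding
pull-back of $M$, and by $Y(B')$ the one in which $B$ is replaced with a
covering $B'\to B$.

\begin{defi}
Let $(v_1,w_1)$ and $(v_2,w_2)$ be two edges of $B'$ above the same edge $e$ of
$B$. \emph{Switching} them consists in replacing them with $(v_1,w_2)$ and
$(v_2,w_1)$.
\end{defi}

The result $B''$ is a covering of $B$ with the same vertices as $B'$. The codes
of $Y(B')$ and $Y(B'')$ are hence defined on the same qubits.

\begin{lemme}\label{lem:switch}
Let $K$ be a circuit on $Y$ with unitary factors, of depth $D$ and radius
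$\rho$, all of whose lifts are logical gates. Assume that $B$ has girth more
than $\max(L,4D\rho+6)$, and that the lift of $K$ to $Y(B')$ acts trivially
whenever $B'$ is $L$--tame. Then, for \emph{every} covering $B'\to B$ and every
$B''$ obtained from it by a switch, the lifts and the projectors satisfy
\[
K''\,\Pi''\Pi'=\Pi''\Pi'\,K' .
\]
\end{lemme}
\begin{proof}
Set $R:=2D\rho$. Let $\Gamma_s$ be the set of vertices whose $i$--th coordinate
is at distance at most $s$ from $\{v_1,w_1,v_2,w_2\}$. By the girth assumption,
$N_{R+2}(e)$ induces a tree in $B$. In $Y(B')$, the set $\Gamma_{R+2}$ consists
hence of two copies of the part of $Y$ above this tree. In $Y(B'')$, these two
copies are crossed above $e$. This picture does not depend on $B'$.

\smallskip\noindent\emph{Reduction to a local identity.}
The factors of $K'$ and $K''$ which are centered outside $\Gamma_\rho$ coincide.
Cancelling them layer by layer, we find that $O:=K''^{-1}K'-1$ is supported in
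$\Gamma_R$, and that it only depends on the above picture. Since $K'$ commutes
with $\Pi'$ and $K''$ with $\Pi''$, the statement amounts to $\Pi''O\Pi'=0$.

\smallskip\noindent\emph{A tame model.}
Let $\widehat B\to B$ be a connected regular covering over which the
$G_i$--covering is trivial, and which covers every component of $B'$. Let
$\widehat e$ be a lift of $e$. By regularity, there is a map of coverings
$\widehat B\sqcup\widehat B\to B'$ which sends the two copies of $\widehat e$ to
the two switched edges. It induces a map
$f\colon Y(\widehat B\sqcup\widehat B)\to Y(B')$, which identifies the two sets
$\Gamma_{R+2}$. We put a hat on the objects attached to
$\widehat B\sqcup\widehat B$ and to its switch at the two copies of
$\widehat e$. Both graphs cover $\widehat B$, so they are $L$--tame. Hence
$\widehat K'$ and $\widehat K''$ act trivially, and
\begin{equation}\label{eq:model}
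\widehat\Pi''O\widehat\Pi'=0 .
\end{equation}
It remains to transfer this identity along $f$. We denote the four stabilizer
groups by $\mathcal S'$, $\mathcal S''$, $\widehat{\mathcal S}'$ and
$\widehat{\mathcal S}''$.

Expand $O$ into Pauli operators $E$ supported in $\Gamma_R$, and group them
according to the double coset $\widehat{\mathcal S}''E\widehat{\mathcal S}'$,
taken up to phases. Operators $\widehat\Pi''E\widehat\Pi'$ from distinct double
cosets are orthogonal for the trace form, so each group satisfies
\eqref{eq:model}. We may therefore assume that
\[
O=\sum_a\lambda_a\,S_a''ES_a',\qquad
S_a''\in\widehat{\mathcal S}'',\quad S_a'\in\widehat{\mathcal S}',
\]
where $E$ and all the terms are supported in $\Gamma_R$.

\smallskip\noindent\emph{Transfer of the relations.}
Write $S_a''$ as a product of checks. Those which are located outside
$\Gamma_{R+1}$ belong also to $\widehat{\mathcal S}'$ and commute with $E$, so we
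move them into $S_a'$. Now $S_a''$ is a product of checks located in
$\Gamma_{R+1}$, and it can be viewed as an element of $\mathcal S''$. It is
supported in $\Gamma_{R+2}$, and hence so is $S_a'$. The latter is then
identified with $f_*S_a'$, which belongs to $\mathcal S'$. With
$\lambda:=\sum_a\lambda_a$, we obtain
\[
\widehat\Pi''O\widehat\Pi'=\lambda\,\widehat\Pi''E\widehat\Pi'
\qquad\text{and}\qquad
\Pi''O\Pi'=\lambda\,\Pi''E\Pi' .
\]
It is thus sufficient to show that $\Pi''E\Pi'\neq0$ implies
$\widehat\Pi''E\widehat\Pi'\neq0$.

\smallskip\noindent\emph{Transfer of the non vanishing.}
If $\Pi''E\Pi'\neq0$, then $E$ commutes with $\mathcal S'\cap\mathcal S''$. The
symplectic orthogonal of an intersection is the sum of the orthogonals. So, up
to a phase, $E=P''P'$ for Pauli operators $P'$ commuting with $\mathcal S'$ and
$P''$ commuting with $\mathcal S''$. Set $\widehat P':=f^*P'$, which commutes with
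$\widehat{\mathcal S}'$, and $\widehat P'':=E\widehat P'^{-1}$. On
$\Gamma_{R+2}$, the operator $\widehat P''$ coincides with $P''$, so it commutes
with the checks of $\widehat{\mathcal S}''$ located in $\Gamma_{R+1}$. It
commutes with the other ones as well, since they belong to
$\widehat{\mathcal S}'$ and avoid the support of $E$. Therefore
\[
\widehat\Pi''E\widehat\Pi'=\widehat P''\,\widehat\Pi''\widehat\Pi'\,\widehat P' .
\]
In the computational basis, the projector of a CSS code has nonnegative entries
and a positive diagonal entry at $|0\cdots0\rangle$. A product of such projectors
is hence nonzero, and this concludes the proof.
\end{proof}

\begin{lemme}\label{lem:tame}
If $B$ has girth more than $L$, then some $L$--tame covering of $B$ is obtained
by switches from the disjoint union of $B$ and of copies of $\widetilde B$.
\end{lemme}
\begin{proof}
Choose a lift $\sigma(v)\in\widetilde B$ of each vertex $v$ of $B$. For each edge
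$e=(v,w)$ of $B$, take two new copies of $\widetilde B$. Consider the lift
$(\sigma(v),w')$ of $e$ in the first one, and its lift $(v',\sigma(w))$ in the
second one. Two switches replace these three edges with
\[
(v,w'),\qquad(\sigma(v),\sigma(w)),\qquad(v',w).
\]
Declare the vertex $\sigma(v)$ of the first copy to be a defect. Away from the
defects, the map given by $\sigma$ on $B$ and by the identity on the copies is a
graph morphism to $\widetilde B$ above $B$. It trivializes the $G_i$--covering.
To leave the two copies attached to $e$, a path starting at the defect must join
the two ends of a deleted edge inside one of them. Distinct defects are hence at
distance more than $L$. Finally, the girth does not decrease in a covering.
\end{proof}

\begin{prop}\label{prop:onedirection}
Under the assumptions of Lemma \ref{lem:switch}, and if moreover the girth of
$B$ exceeds $4(D+2)\rho+6$, the circuit $K$ acts trivially on $\Q(Y)$.
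\end{prop}
\begin{proof}
Let $\Pi_0,\ldots,\Pi_m$ be the projectors along the sequence of switches given
by Lemma \ref{lem:tame}, and $K_0,\ldots,K_m$ be the lifts of $K$. As noted above,
$T:=\Pi_0\Pi_1\cdots\Pi_m$ is nonzero. By Lemma \ref{lem:switch}, and since the
last covering is tame,
\[
K_0T=TK_m=T .
\]
The first code is the tensor product of $\Q(Y)$ with copies of
$\Q(Y(\widetilde B))$. As $\widetilde B$ is $L$--tame, $K_0$ acts on it as
$K\otimes1$. So $K$ fixes a nonzero vector of $\Q(Y)$, obtained by contracting a
vector of the image of $T$ with a linear form on the other factors.

This vector does not depend on $K$. The argument applies also to $PKP^{-1}$, for
every product $P$ of pure operators, since this is a circuit of depth $D+2$ which
satisfies the same assumptions. The subspace of $\Q(Y)$ fixed by all these
conjugates is hence nonzero. It is invariant under the logical Pauli group,
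which acts irreducibly, so it is the whole of $\Q(Y)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:descent}}
Let $D$ and $\rho$ be the depth and the radius of $K$, and assume that $K$ does
not act trivially. Since it is unitary on $\Q(M)$, the number
$a:=\tr(K\Pi)-\tr\Pi$ is nonzero. Let $\mathcal R\subset\mathbb C$ be the ring
generated by $1/2$, $1/a$ and the entries of the factors of $K$. Let
$\mathfrak m$ be a maximal ideal of $\mathcal R$. The field
$\mathcal R/\mathfrak m$ is finitely generated as a ring, hence finite, and we
denote by $p$ its characteristic.

Free groups are residually finite $p$--groups. Each $B_i$ has thus a connected
regular covering $B_i^\circ$, whose degree is a power of $p$ and whose girth
exceeds $\max(L,4(D+2)\rho+6)$. Let $M^\circ:=M(B_1^\circ,\ldots,B_t^\circ)$, and
$p^k$ be its degree over $M$. The projector $\Pi$ is a circuit, with a factor
$(1+S)/2$ for each check $S$, and its lift is $\Pi^\circ$. Lemma
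\ref{lem:congruence} gives
\[
\tr(K^\circ\Pi^\circ)-\tr\Pi^\circ\equiv a^{p^k}\not\equiv0\pmod{\mathfrak m},
\]
so $K^\circ$ does not act trivially.

On the other hand, we claim that the lift of $K$ to
$M(B_1^\circ,\ldots,B_i^\circ,B_{i+1}',\ldots,B_t')$ acts trivially, for all
$L$--tame coverings $B_h'\to B_h^\circ$ with $h>i$. For $i=0$ this is the
hypothesis, and Proposition \ref{prop:onedirection} provides the step from $i-1$
to $i$. For $i=t$, we get a contradiction.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Logical gates of product codes}\label{sec:gates}

\subsection{The tame case}

In this subsection, $M'=M(B_1',\ldots,B_t')$ is $L$--tame, and $\Delta_i$ is the
set of defects of $B_i'$.

\begin{defi}
A set $W_i$ of vertices of $B_i'$ is \emph{$s$--thin} if
$W_i\subset N_s(\Delta_i\cup A)$ for some set $A$ with at most $s$ elements. A
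family $W=(W_1,\ldots,W_t)$ is $s$--thin if all its members are. For $c\geq0$, we
set
\[
\Grid(W,c):=\{x\in M'\mid x_i\in W_i\text{ for at least $c$ indices $i$}\}.
\]
\end{defi}

Operations on families are performed coordinatewise. If $W$ is $s$--thin, then
$N_u(W)$ is $(s+u)$--thin, and $N_u(\Grid(W,c))\subset\Grid(N_u(W),c)$. If $W$ and
$W'$ are disjoint, then
\begin{equation}\label{eq:grids}
\Grid(W,c)\cap\Grid(W',c')\subset\Grid(W\cup W',c+c'),
\end{equation}
and this set is empty when $c+c'>t$.

\begin{lemme}\label{lem:thin}
Set $s^*:=(s+1)(2s+1)$. If $L>2s^*+1$, then the components of the graph induced
by an $s$--thin set are trees of diameter at most $2s^*$.
\end{lemme}
\begin{proof}
Attach to each vertex of the set a center in $\Delta_i\cup A$, at distance at
most $s$. Adjacent vertices have centers at distance at most $2s+1$. If the
centers of a component included two defects, then two distinct defects would be
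at distance at most $s^*$. So a component has at most $s+1$ centers, and it lies
in a ball of radius $s^*$. This ball induces a tree.
\end{proof}

\begin{lemme}\label{lem:span}
Let $W$ be $s$--thin, with $L$ large enough in terms of $s$. Up to a stabilizer,
every pure operator of codimension $c$ is a product of pure operators of the same
type, each of which is supported in some $\Grid(W',c)$, where $W'$ is disjoint
from $W$ and $W\cup W'$ is $(s+2)$--thin.
\end{lemme}
\begin{proof}
By transposition, it is enough to deal with the $X$ type. Let
$\widetilde\CC_i=(\partial\colon\widetilde C^0\to\widetilde C^1)$ be the $i$--th
factor, pulled back to $\widetilde{B_i'}$. It is a complex of free
$\F[G_i]$--modules and, with $G:=G_1\times\cdots\times G_t$,
\[
\CC(M')=\big(\widetilde\CC_1\otimes\cdots\otimes\widetilde\CC_t\big)
\otimes_{\F[G]}\F[\Omega].
\]
We first decompose the identity of $\widetilde\CC_i$, up to an equivariant
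homotopy. Chain maps are written as pairs, and $p_A$ denotes the projection of
$\widetilde C^1$ onto the vertices above $A\subset B_i'$.

Let $\Delta^+$ be the set of vertices of degree $1$ in $N_1(\Delta_i)$, where the
degree refers to the grading, and set $p:=1+p_{\Delta^+}$. The $G_i$--covering is
trivial outside $\Delta^+$, so $p\partial=\partial_0\otimes\mathrm{Id}_{\F[G_i]}$
for some $\F$--linear map $\partial_0$. Choose $h_0$ such that
$\partial_0h_0\partial_0=\partial_0$, and set $h:=(h_0\otimes\mathrm{Id})p$. The
chain map $\varphi:=(1+h\partial,1+\partial h)$ is homotopic to the identity, and
$p(1+\partial h)\partial=0$. For each vertex $w\notin\Delta^+$ of degree $1$, the
pair $(0,p_w(1+\partial h))$ is hence a chain map. After subtracting all of them
from $\varphi$, there remains a chain map whose image in degree $1$ lies above
$\Delta^+$. So $\varphi$ is a sum of equivariant chain maps $\varphi_a$, each of
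whose images in degree $1$ lies above $\Delta^+$ or above a single vertex $w$.

We now push these images off $W_i$. By Lemma \ref{lem:thin}, the edges meeting
$W_i$ form a forest, and so do their lifts. By Lemma \ref{lem:forest} applied to
${}^t\partial$, the map $p_{W_i}\partial$ is onto the free module
$p_{W_i}\widetilde C^1$. It has an equivariant right inverse $q$, which we can
take with values above $N_1(W_i)$. With $k:=qp_{W_i}$, the chain map
$\psi:=(1+k\partial,1+\partial k)$ is homotopic to the identity. In degree $1$, it
modifies vectors only above $N_2(W_i)$, and its image vanishes above $W_i$. The
identity is therefore homotopic to $\sum_a\psi\varphi_a$, and each term has its
image in degree $1$ above a set of the form
\[
W_i':=\big(N_2(W_i)\cup\Delta^+\cup\{w\}\big)\setminus W_i .
\]

Taking the tensor product over $i$, we write the identity of $\CC(M')$, up to
homotopy, as a sum of chain maps. A vertex of degree $j$ has $j$ coordinates of
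degree $1$, so each of these maps sends the vectors of degree $j$ into the
corresponding $\Grid(W',j)$. We conclude by applying this decomposition to a
vector $a$ with $\partial a=0$.
\end{proof}

The number of sparse operators given by Lemma \ref{lem:span} is not bounded, and
commutators are not additive. To keep ranges under control, we pass through the
sparse operators one at a time. We define three sets of unitaries of $\Q(M')$.
\begin{itemize}
\item $\mathcal G(s)$ consists of the restrictions of the logical gates of range
$s$.
\item For $c\leq t$, $\mathcal E(c,s)$ consists of the restrictions of the logical
gates of range $s$ which are supported in $\Grid(W,c)$ for some $s$--thin $W$.
For $c>t$, we set $\mathcal E(c,s):=\{1\}$.
\item $\mathcal T(c,s)$ consists of the endpoints of the sequences
$1=g_0,g_1,\ldots,g_n$ in $\mathcal G(s)$ such that
$g_{a-1}^{-1}g_a\in\mathcal E(c,s)$ for all $a$.
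\end{itemize}

\begin{lemme}\label{lem:chain}
Let $L$ be large enough in terms of $s$. If $g\in\mathcal T(c,s)$ and $P$ is a
pure operator of codimension $c'$, then $[g,P]\in\mathcal T(c+c',8s+2)$.
\end{lemme}
\begin{proof}
We may assume that $c\leq t$. It is enough to join $[g,P]$ to $[g\gamma,P]$ by an
admissible sequence, for any $g\in\mathcal G(s)$ and $\gamma\in\mathcal E(c,s)$.
Represent $\gamma$ by a gate supported in $\Grid(W,c)$. Apply Lemma
\ref{lem:span} to this $W$ to write $P=P_1\cdots P_n$ on $\Q(M')$, and set
$Q_b:=P_1\cdots P_b$. The elements
\[
h_b:=g\,[\gamma,Q_b]\,g^{-1}\,[g,P]
\]
belong to $\mathcal G(6s)$, with $h_0=[g,P]$ and $h_n=[g\gamma,P]$. From the
identity $[\gamma,Q_b]=[\gamma,Q_{b-1}]\,Q_{b-1}[\gamma,P_b]Q_{b-1}^{-1}$, we get
\[
h_{b-1}^{-1}h_b=u\,[\gamma,P_b]\,u^{-1},\qquad\text{with}\quad
u:=[g,P]^{-1}g\,Q_{b-1}\in\mathcal G(3s).
\]
Let $\Grid(W',c')$ be the set which supports $P_b$. If $c+c'>t$, then
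$[\gamma,P_b]=1$ by \eqref{eq:grids}. Otherwise, by \eqref{eq:support} and
\eqref{eq:grids}, the element $h_{b-1}^{-1}h_b$ is represented by a gate of range
$8s$ supported in $\Grid(N_{4s}(W\cup W'),c+c')$. The family $N_{4s}(W\cup W')$ is
$(5s+2)$--thin.
\end{proof}

\begin{prop}\label{prop:tame}
Let $L$ be large enough in terms of $r$ and $t$. If $U'$ is a logical gate of
range $r$ on $M'$, and if $P_1,\ldots,P_m$ are pure operators with
$\sum_a\codim P_a>t$, then $[U',P_1,\ldots,P_m]$ acts trivially.
\end{prop}
\begin{proof}
Since codimensions are positive, we may assume that $m\leq t+1$. The set
$\Grid(W,0)$ is the whole of $M'$, so $U'$ restricts to an element of
$\mathcal T(0,r)$. We apply Lemma \ref{lem:chain} $m$ times, and note that
$\mathcal T(c,s)=\{1\}$ for $c>t$.
\end{proof}

\subsection{Two commutator results}

We return to an arbitrary product code $\Q(M)$.

\begin{theo}\label{thm:main}
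Assume that $\sys(M)>6r+6$. If $U$ is a logical gate of range $r$, and if
$P_1,\ldots,P_m$ are pure operators with $\sum_a\codim P_a>t$, then
$[U,P_1,\ldots,P_m]$ acts trivially.
\end{theo}
\begin{proof}
The commutator is a word in $UP_1U^{-1}$ and the $P_a$, hence a circuit. By Lemma
\ref{lem:lift}, its lift along a covering $f$ is the logical gate
$[U',f^*P_1,\ldots,f^*P_m]$. For $L$ large, this lift acts trivially on all
$L$--tame coverings by Proposition \ref{prop:tame}. We conclude with Theorem
\ref{thm:descent}.
\end{proof}

When $t=2j$, the condition holds for any three pure operators. This implies that
$U$ acts as a Clifford gate. Indeed, $[U,P_1,P_2]$ commutes with the logical
Pauli group, so it is a scalar, and then $[U,P_1]$ is a Pauli operator. In this
case, we can weaken the hypothesis on $M$.

\begin{theo}\label{thm:middle}
Assume that $t=2j$. There is a constant $R$, depending only on $r$ and $t$, with
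the following property. If the number of qubits, ancillas excepted, at the
vertices which are not $R$--regular is smaller than the minimum distance of
$\Q(M)$, then every logical gate of range $r$ acts as a Clifford gate.
\end{theo}
\begin{proof}
Let $U$ be such a gate and $P_1$ be a pure operator. We must show that
$V:=UP_1U^{-1}$ acts as a Pauli operator, that is, that $[V,P_2,P_3]$ acts
trivially for all pure $P_2$ and $P_3$. By the distance assumption, every pure
operator supported on the vertices which are not $R$--regular is a stabilizer. The
duality argument of Lemma \ref{lem:local}(ii) allows us then to take $P_1$
supported on $R$--regular vertices. We shall choose $R\geq3r+3$. So, although $U$
itself may not lift, $V$ lifts along every covering $f$ to a logical gate
$V'=\alpha(f^*P_1)$ of range $2r$.

By Theorem \ref{thm:descent}, it is enough to prove that $[V',P,P']$ acts
trivially, for all pure operators $P$ and $P'$ on an $L$--tame covering $M'$, with
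$L$ large. By Proposition \ref{prop:tame}, $V'$ acts as a Clifford gate. Hence
$[V',P,P']$ acts as a sign, which is multiplicative in $P$ and in $P'$. By Lemma
\ref{lem:span}, we may first assume that $P$ is supported in $\Grid(W_0,j)$, with
$W_0$ a $2$--thin family. Setting $W:=N_{2r}(W_0)$, we may then assume that $P'$ is
supported in $\Grid(W',j)$, with $W'$ disjoint from $W$ and $W\cup W'$ a
$(2r+4)$--thin family. Let $\Sigma:=\Grid(W\cup W',t)$.

The set $N_{r+1}(\Sigma)$ lies above a product of $(3r+5)$--thin sets, and a
covering of a product of trees is trivial. By Lemma \ref{lem:thin}, the components
of the graph induced by $N_{r+1}(\Sigma)$ have hence diameter at most some
$\delta=\delta(r,t)$ in $M'$. We take $R:=\delta+3r+3$.

Let $\Gamma$ be a component which meets the support of $f^*P_1$. It lies in a ball
of radius $\delta$ around a vertex above an $R$--regular one. By Lemma
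\ref{lem:local}(ii), we can remove $\Gamma\cap N_r(\Sigma)$ from the support of
$f^*P_1$ by multiplying it with checks located in $\Gamma$. These checks lie above
$(3r+3)$--regular vertices, and they do not act on the rest of $N_r(\Sigma)$.
Doing so for each $\Gamma$, we get a pure operator $P_1'$ whose support avoids
$N_r(\Sigma)$. By Lemma \ref{lem:lift}, the unitary $V'':=\alpha(P_1')$ acts on
$\Q(M')$ as $V'$ does, it has range $2r$, and its support avoids $\Sigma$. By
\eqref{eq:support}, $[V'',P]$ is supported in $\Grid(W,j)\setminus\Sigma$. By
\eqref{eq:grids}, this set does not meet the support of $P'$, so $[V'',P,P']=1$.
\end{proof}

\subsection{Some direct consequences}

A \emph{phase polynomial of degree at most $\ell$} is a function $f$ from $\F^k$ to
the unit circle whose $(\ell+1)$--fold derivatives are all equal to $1$, the
derivative along $a$ being $x\mapsto f(x)/f(x+a)$. The diagonal gate defined by $f$
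lies in level $\ell$ of the Clifford hierarchy. The second derivative along $(a,a)$
is the square of the derivative along $a$, so $f^2$ has degree at most $\ell-1$, and
$f^{2^\ell}$ is constant. There are hence finitely many such functions, up to
constants.

\begin{cor}\label{cor:structure}
Assume that $\sys(M)>6r+6$, and set $\ell:=\lfloor t/\min(j,t-j)\rfloor$. Let $U$
be a logical gate of range $r$.
\begin{enumerate}[(i)]
\item If $j=t/2$, then $U$ acts as a Clifford gate.
\item If $j<t/2$, then $U$ acts in the logical $Z$--basis as
$|x\rangle\mapsto f(x)|Ax+b\rangle$, where $A$ is an invertible linear map and $f$
is a phase polynomial of degree at most $\ell$.
\item If $j>t/2$, the same holds in the logical $X$--basis.
\end{enumerate}
Up to phases, the logical gates of range $r$ generate a finite group of unitaries
of $\Q(M)$, contained in level $\ell$ of the Clifford hierarchy. In particular,
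they are not universal.
\end{cor}
\begin{proof}
Point (i) was noted above, and (iii) follows from (ii) by transposition. Assume
that $j<t/2$, and restrict all operators to $\Q(M)$. We use Theorem
\ref{thm:main} three times. Since $2(t-j)>t$, the operator $[U,Z^b]$ commutes with
all the logical $Z$ operators, so it is diagonal. Since $(t-j)+j+1>t$, every
$[U,Z^b,X^a]$ is a scalar. So $[U,Z^b]$ is a diagonal Pauli operator, and $U$
normalizes the group of operators $\pm Z^b$. It follows that $U$ is the
permutation $x\mapsto Ax+b$ for some $A$ and $b$, followed by a diagonal gate $g$.
For $m\geq2$, the commutator $[U,X^{a_1},\ldots,X^{a_m}]$ is the derivative of $g$
along $Aa_1,a_2,\ldots,a_m$. Since $(\ell+1)j>t$, the function $g$ has degree at most
$\ell$, and so has $f(x):=g(Ax+b)$.

In each of the three cases, the gates described form a group which is finite up to
phases and contained in level $\ell$.
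\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Application to known families}\label{sec:families}

\subsection{Toric codes}

Take for factors the cochain complexes of $t$ long cycles, and $M=\BB$. We get the
toric code in degree $j$ of the $t$--dimensional torus. Assume that $j\leq t/2$, set
$\ell:=\lfloor t/j\rfloor$ and stack $\ell$ copies. Let $T$ be a coordinate subtorus
of dimension $\ell j$. The cup product gate (see {\it e.g.}\ \cite{BDET})
\[
|a_1,\ldots,a_\ell\rangle\longmapsto
(-1)^{\langle a_1\smile\cdots\smile a_\ell,\,T\rangle}|a_1,\ldots,a_\ell\rangle
\]
has a range bounded in terms of $t$. It acts on the code through a nonzero
$\ell$--linear form, so it lies in level $\ell$ and in no lower one. The bound of
Corollary \ref{cor:structure} is hence sharp for all $t$ and $j$.

\subsection{Panteleev--Kalachev and Dinur--Hsieh--Lin--Vidick codes}

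Let $G$ be a finite group with two symmetric generating sets $A_1$ and $A_2$. The
quadripartite left-right Cayley complex has vertex set $G\times\{0,1\}^2$ and squares
\[
\{(g,00),(a_1g,10),(ga_2,01),(a_1ga_2,11)\},\qquad a_1\in A_1,\ a_2\in A_2 .
\]
Its subdivision $M$ covers $B_1\times B_2$, where $B_i$ is the subdivision of the
graph with two vertices and $|A_i|$ edges between them. The codes of \cite{PK} and
\cite{DHLV} are product codes on $M$, with $t=2$ and $j=1$. Their factors are Tanner
complexes, or transposes of such, as in Example \ref{ex:classical}. For suitable
fixed local codes, they are asymptotically good when $G=\mathbf{PSL}_2(\mathbb F_q)$
and the Cayley graphs are the Ramanujan graphs of \cite{LPS}, whose girth tends to
infinity with $q$.

\begin{cor}\label{cor:PK}
Consider a family of product codes on such complexes, with fixed factors, with
$G=\mathbf{PSL}_2(\mathbb F_q)$, and with Cayley graphs whose girths tend to infinity.
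Assume that the distance $d$ and the length $n$ satisfy $d/n^{1/3}\to\infty$, which
is the case for good codes. Then, for every $r$ and for $n$ large enough, all the
logical gates of range $r$ act as Clifford gates.
\end{cor}
\begin{proof}
Let $R$ be given by Theorem \ref{thm:middle}. A vertex which is not $R$--regular lies
on a non contractible loop of length at most $2R$. It is hence at bounded distance
from a vertex $(g,00)$ fixed by a non trivial element of
$\pi_1(B_1)\times\pi_1(B_2)$ of bounded length. There are boundedly many such
elements, and each one acts as $g\mapsto h_1gh_2$, with $(h_1,h_2)\neq(1,1)$ once the
girths are large. If it has a fixed point, then $h_1\neq1$, and its fixed points form
a coset of the centralizer of $h_1$. This centralizer has $O(q)$ elements, whereas $n$
is of order $q^3$. So only $O(n^{1/3})$ qubits are located at vertices which are not
$R$--regular, and Theorem \ref{thm:middle} applies.
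\end{proof}

The statement covers the case $A_1=A_2$, where the systole stays bounded. It also
covers gates which use ancillas, or which couple a fixed number of stacked copies.

\subsection{Quantum Tanner codes}

Let $C_i\subset\F^{A_i}$ be two codes with distance and dual distance at least two.
On the same complex, the quantum Tanner code \cite{LZ1,LZ2} has one qubit on each
square. The squares around a vertex are indexed by $A_1\times A_2$. The $X$--checks
span $C_1\otimes C_2$ around the vertices of types $00$ and $11$, and the $Z$--checks
span $C_1^\perp\otimes C_2^\perp$ around those of types $01$ and $10$.

\begin{cor}\label{cor:Tanner}
Corollary \ref{cor:PK} holds for quantum Tanner codes.
\end{cor}
\begin{proof}
We relate the code to a product code, much as in \cite{LZ1}. Consider the complex on
$B_i$ which carries $C_i$, in degree $0$, at the two original vertices, and $\F$ at the
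midpoints, with the coordinate maps. In the product code $\Q(M)$, the qubits sit on
the edges of the left-right Cayley complex. Each edge has exactly one end $u$ of type
$01$ or $10$, and the edges at $u$ carry the source of the sum map
\[
\sigma_u\colon(\F^{A_1}\otimes C_2)\oplus(C_1\otimes\F^{A_2})
\longrightarrow\F^{A_1\times A_2}.
\]
The kernel of $\sigma_u$ is spanned by the $X$--checks located at $u$, and its image is
$(C_1^\perp\otimes C_2^\perp)^\perp$. The $Z$--check of a square says that the two maps
$\sigma_u$ which see this square give it the same value.

A change of basis around $u$ splits off the kernel, as qubits in the state
$|+\rangle$. After adding ancillas, a second one replaces the remaining qubits with
$\F^{A_1\times A_2}$, subject to the $Z$--checks $C_1^\perp\otimes C_2^\perp$. Each
square now carries two qubits which are constrained to be equal, and a CNOT gate puts
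one of them in the state $|0\rangle$. What remains is the quantum Tanner code.

A CNOT circuit of bounded range thus maps $\Q(M)$, with ancillas, to the quantum
Tanner code tensored with a product state. Conjugating by this circuit changes ranges
by an additive constant, and preserves the property of acting as a Clifford gate. The
lengths and the distances of the two codes agree up to constant factors, so Corollary
\ref{cor:PK} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
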